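\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{corollary}[theorem]{Corollary}
\def\eps{\varepsilon}
\def\dif{{\mathord{{\rm d}}}}
\def\<{\langle}\def\>{\rangle}
\def\mR{{\mathbb R}}\def\mZ{{\mathbb Z}}\def\mS{{\mathbb S}}
\def\mE{{\mathbb E}}\def\mT{{\mathbb T}}\def\mX{{\mathbb X}}
\def\bL{{\mathbf L}}\def\bT{{\mathbf T}}
\def\cA{{\mathcal A}}\def\cF{{\mathcal F}}\def\cJ{{\mathcal J}}
\def\cK{{\mathcal K}}\def\cL{{\mathcal L}}\def\cM{{\mathcal M}}\def\cN{{\mathcal N}}
\def\sB{{\mathscr B}}\def\sP{{\mathscr P}}
\def\osc{\operatorname{osc}}
\def\geq{\geqslant}\def\leq{\leqslant}
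\allowdisplaybreaks

\begin{document}

\title[Bellman equations with singular L\'evy measures]{$L^p$-maximal regularity of Bellman equations with singular L\'evy measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the nonlocal Bellman equation
$$
\inf_a\Big\{\int_{\mR^d}[u(x+y)+u(x-y)-2u(x)]\,\nu^a_x(\dif y)+f^a(x)\Big\}=\lambda u(x),
$$
where the $\nu^a_x$ are nondegenerate symmetric $\alpha$-stable L\'evy measures, $\alpha\in(0,2)$. Their spherical measures may be singular and need only be uniformly continuous in $x$ for the weak topology. For all large $p$ we prove that there is a unique solution in $H^{\alpha,p}$ whenever $\sup_a|f^a|\in L^p$. This is a nonlocal form of Caffarelli's $W^{2,p}$-theorem. We also prove the Evans--Krylov theorem for arbitrary families of symmetric L\'evy operators with symbols comparable to $|\xi|^\alpha$, assuming neither densities nor homogeneity.
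\end{abstract}

\maketitle

\section{Introduction}

Let $L_t$ be a symmetric pure jump L\'evy process in $\mR^d$. Suppose that one steers the equation
\begin{align}\label{SDE}
\dif X_t=\sigma^{a_t}(X_{t-})\dif L_t,\ \ X_0=x,
\end{align}
by a control $a_t$ so as to minimize $\mE\int_0^\infty{\rm e}^{-\lambda t}f^{a_t}(X_t)\dif t$. Dynamic programming leads to the Bellman equation
\begin{align}\label{Bell}
\inf_a\big\{\cL^{\nu^a_x}u(x)+f^a(x)\big\}=\lambda u(x).
\end{align}
Here $\nu^a_x$ is half the L\'evy measure of $\sigma^a(x)L_t$, and
$$
\cL^\nu u(x):=\int_{\mR^d}\cJ_yu(x)\,\nu(\dif y),\qquad \cJ_yu(x):=u(x+y)+u(x-y)-2u(x).
$$

For Brownian noise, the regularity theory of the Bellman equation rests on two theorems. Evans \cite{Ev} and Krylov \cite{Kr} proved that solutions are $C^{2,\gamma}$ when the data are regular. Caffarelli \cite{Ca} proved that they are $W^{2,p}$ when the data are in $L^p$ with $p>d$.

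For jump noise, the first theorem was obtained by Caffarelli and Silvestre \cite{CS2} when the L\'evy measures have smooth densities comparable to $|y|^{-d-\alpha}$. Serra \cite{Se} removed the smoothness; see also \cite{JiX} and the book \cite{FR1}. These proofs use weak Harnack inequalities or H\"older estimates for equations with measurable coefficients. They do not cover \eqref{SDE} when $L_t$ has independent stable components, as in \cite{BC}, since $\nu^a_x$ is then carried by $d$ lines which turn with $a$ and $x$. The natural ellipticity condition is only that the symbols be comparable to $|\xi|^\alpha$. Under this condition Fern\'andez-Real and Ros-Oton \cite{FR2} proved Schauder and Cordes--Nirenberg estimates for {\it linear} equations, and they posed the H\"older estimate for measurable coefficients as an open question.

Much less is known about the second theorem. As far as we know, the available results are the $W^{\alpha,\eps}$-estimate of Yu \cite{Yu} and the $W^{\alpha,p}$ a priori estimate of Kitano \cite{Ki}. Both concern the special kernels
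$$
(y\cdot Ay)|y|^{-d-\alpha-2}
$$
of Guillen and Schwab \cite{GS}, for which the equation can be expressed through the Hessian of a Riesz potential of $u$. Some restriction on the kernels is unavoidable. Dong, Jung and Kim \cite{DJK}, adapting a construction of C.~Liu, exhibit linear operators with kernels $k(x,y)|y|^{-d-\alpha}$, where $k\asymp1$ is uniformly continuous in $x$, for which the $L^p$-estimate fails for every $p$. See also the counterexample of Jiang and Xu \cite{JX} to integral Aleksandrov--Bakelman--Pucci estimates.

Our starting point is an idea of Chen and Zhang \cite[Lemmas 2.2 and 3.1]{CZ}. They considered L\'evy operators that depend H\"older continuously on a {\it finite dimensional} parameter, and observed that for large $p$ the supremum over the parameter can be taken inside the $L^p$-norm. They used this to freeze the coefficients of a linear operator and so to solve a martingale problem. Now a Bellman operator is itself an extremum over operators. Moreover, every symmetric stable operator is an average of one-dimensional ones, which are parametrized by the sphere. The same idea therefore bears on \eqref{Bell}, and we use it to build an $L^p$-theory for this equation.

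We obtain the following two results, for every $d\geq1$ and $\alpha\in(0,2)$.
\begin{enumerate}[(i)]
\item For all large $p$, equation \eqref{Bell} is uniquely solvable in $H^{\alpha,p}$, and
$$
\|u\|_{\alpha,p}\leq C\big\|\sup\nolimits_a|f^a|\big\|_p
$$
(Theorem \ref{Main}). This holds for arbitrary uniformly nondegenerate symmetric stable measures $\nu^a_x$ whose spherical measures are bounded and weakly uniformly continuous in $x$, uniformly in $a$. It also holds for \eqref{SDE} with equicontinuous nondegenerate $\sigma^a$ whenever the exponent of $L_t$ is comparable to $|\xi|^\alpha$ (Corollary \ref{CoSDE}).

\vspace{2mm}

\item Suppose that the $\nu^a$ do not depend on $x$ and have symbols comparable to $|\xi|^\alpha$, with no further structure. Then H\"older continuous viscosity solutions with H\"older data are $C^{\alpha+\gamma}$ in the interior, hence classical (Theorem \ref{EK}).
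\end{enumerate}
Both follow from one Liouville theorem, whose proof uses only the strong maximum principle and convexity. For (i) we need in addition barriers for $L^q$-data, which we construct from a BMO form of the idea of \cite{CZ}. We do not determine the best range of $p$, and our constants are not uniform as $\alpha\to2$.

Several other devices are borrowed. The reduction to a Liouville theorem by blow-up follows \cite{Se}. One-sided bounds for second differences were obtained in \cite{RTW} for regular kernels, by a different method. The passage from a one-sided bound for a single linear operator to an $L^1$-bound appears in \cite{CS2}, and sharp functions are used for fully nonlinear equations in \cite{DKL}. The construction in Lemma \ref{LeBMO} was suggested by the work of Uchiyama \cite{Uc} and of De Philippis and Rindler \cite{DR}.

Section 2 contains the assumptions and the linear estimates. In Section 3 we prove the Liouville theorem and deduce (ii). The barriers are built in Section 4. In Section 5 we prove (i), first for constant coefficients and then by freezing.

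\medskip

Convention: We write $A\preceq B$ for $A\leq CB$. Unless otherwise stated, constants depend only on $d,\alpha$, on the quantities $\Lambda,\Theta$ introduced below, and on the exponents in use. We put $|D|=(-\Delta)^{1/2}$ and $\Delta^{\frac\alpha2}=-|D|^\alpha$, and $H^{\alpha,p}$ is the Bessel potential space with norm $\|u\|_{\alpha,p}=\|u\|_p+\|\Delta^{\frac\alpha2}u\|_p$. Standard facts on singular integrals, BMO, sharp functions and Whitney cubes can be found in \cite{St1,St2}.

\section{Preliminaries}

\subsection{Classes of L\'evy measures}
Fix $\Lambda\geq1$. Let $\bL$ be the set of symmetric measures $\nu$ on $\mR^d\setminus\{0\}$ such that
$$
\nu(|y|\geq r)\leq\Lambda r^{-\alpha},\ \ r>0.
$$
Let $\bL_{non}$ consist of those $\nu\in\bL$ for which
$$
\int_{|y|\leq r}(e\cdot y)^2\nu(\dif y)\geq\Lambda^{-1}r^{2-\alpha},\ \ r>0,\ |e|=1.
$$
The symbol of $-\cL^\nu$ is $\psi_\nu(\xi)=2\int(1-\cos\xi\cdot y)\nu(\dif y)$. Up to the value of $\Lambda$, we have $\nu\in\bL_{non}$ if and only if $\psi_\nu(\xi)\asymp|\xi|^\alpha$ (see \cite{FR1,FR2}).

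For $\nu\in\bL$ and $0\leq\beta<\alpha$, summation over dyadic annuli gives
\begin{align}\label{Mom}
\int\big(|y|^2\wedge r^{2-\beta}|y|^\beta\big)\nu(\dif y)\preceq r^{2-\alpha}.
\end{align}
There is also $c_0=2^{-n_0}$, with $n_0\geq1$ an integer, such that for $\nu\in\bL_{non}$, $r>0$ and $|e|=1$,
\begin{align}\label{Cone}
\nu(\Gamma_{e,r})\geq c_0r^{-\alpha},\qquad\Gamma_{e,r}:=\{y:|y|\leq r,\ |e\cdot y|\geq c_0r\}.
\end{align}
Indeed, \eqref{Mom} with $\beta=0$ yields $\Lambda^{-1}r^{2-\alpha}\leq r^2\nu(\Gamma_{e,r})+C(c_0r)^{2-\alpha}$. We shall also use the product rule
\begin{align}\label{Prod}
\cL^\nu(\chi u)=\chi\cL^\nu u+u\cL^\nu\chi+2\int(\chi(\cdot+y)-\chi)(u(\cdot+y)-u)\nu(\dif y).
\end{align}

The $L^p$-theory, but not Section 3, requires the following structure.
\begin{itemize}
\item[{\bf (H)}] $\Theta\subset\mR^m$ is compact and $(\nu_\theta)_{\theta\in\Theta}\subset\bL$. For every $r>0$ and every Lipschitz function $\phi$ supported in $\{r\leq|y|\leq4r\}$,
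$$
\Big|\int\phi\,\dif\nu_\theta-\int\phi\,\dif\nu_{\theta'}\Big|\leq\Lambda r^{1-\alpha}\,{\rm Lip}(\phi)\,|\theta-\theta'|.
$$
\end{itemize}
For a probability measure $\Sigma$ on $\Theta$, write $\nu_\Sigma:=\int\nu_\theta\Sigma(\dif\theta)$ and $\cL^\Sigma:=\cL^{\nu_\Sigma}$. Set
$$
\cK:=\{\Sigma:\nu_\Sigma\in\bL_{non}\},
$$
and assume $\cK\neq\emptyset$. This set is convex. It is weakly compact, because $\Sigma\mapsto\int_{|y|\leq r}(e\cdot y)^2\dif\nu_\Sigma$ is upper semicontinuous. The individual $\nu_\theta$ may be degenerate. We define the subadditive operators
$$
\sP u:=\sup_{\nu\in\bL_{non}}\cL^\nu u,\qquad\sP_\cK u:=\sup_{\Sigma\in\cK}\cL^\Sigma u\leq\sP u.
$$

\begin{example}\label{Ex}\rm
In both cases below, {\bf (H)} holds with a suitable $\Lambda$.

(a) Let $\Theta=\mS^{d-1}\times[0,K]$, and let $\nu_{(e,s)}$ be the image of $s|t|^{-1-\alpha}\dif t$ under $\mR\ni t\mapsto te$. A symmetric $\alpha$-stable measure has the form $\int\nu_{(e,1)}\mu(\dif e)$. If the spherical measure $\mu$ has mass $s\in(0,K]$, this equals $\nu_\Sigma$ for $\Sigma=(\mu/s)\otimes\delta_s$. Note that $\Sigma$ depends weakly continuously on $\mu$.

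(b) Let $\Theta$ be a compact set of invertible matrices, and let $\nu_\sigma$ be the image of one fixed $\nu\in\bL_{non}$ under $y\mapsto\sigma y$. Then all Dirac masses belong to $\cK$.
\end{example}

The dilation $\nu\mapsto r^\alpha\nu(r\,\cdot)$ preserves $\bL$, $\bL_{non}$, {\bf (H)} and $\cK$. No constant below depends on the particular family $(\nu_\theta)$, so all our estimates can be rescaled.

\subsection{Estimates that are uniform in the parameter}
Put
$$
\kappa:=(\alpha\wedge1)/4,\qquad q_1:=4(d+m)/\kappa,\qquad\mX:=C^{\kappa/2}(\Theta).
$$
The next lemma is the form of \cite[Lemma 2.2]{CZ} that we need.

\begin{lemma}\label{LePar}
Let $q\geq q_1$, and let $F_\theta$, $\theta\in\Theta$, be functions on a measure space with $\|F_\theta\|_q\leq A$ and $\|F_\theta-F_{\theta'}\|_q\leq A|\theta-\theta'|^\kappa$. Then $F$ has a version with values in $\mX$, and $\big\|\,\|F\|_\mX\big\|_q\preceq A$.
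\end{lemma}
\begin{proof}
Let $\Theta_0\subset\Theta_1\subset\cdots$ be maximal $2^{-n}$-separated subsets of $\Theta$. Let $\xi_n$ be the maximum of $|F_\theta-F_{\theta'}|$ over $\theta,\theta'\in\Theta_n$ with $|\theta-\theta'|\leq2^{3-n}$. There are at most $C2^{nm}$ such pairs, so $\|\xi_n\|_q\preceq A2^{nm/q-n\kappa}$. By chaining, the $C^{\kappa/2}$-norm of $F$ on $\bigcup_n\Theta_n$ is at most $C\max_{\Theta_0}|F_\theta|+C\sum_n2^{n\kappa/2}\xi_n$. Take $L^q$-norms and extend by continuity.
\end{proof}

For a ball $B$, let $g_B$ be the average of $g$ over $B$, and set
$$
[g]_{q,B}:=\Big(\frac1{|B|}\int_B|g|^q\Big)^{1/q},\qquad
\osc_q(g,B):=\Big(\frac1{|B|^2}\int_B\!\int_B|g(x)-g(x')|^q\dif x\dif x'\Big)^{1/q}.
$$
For $\mX$-valued functions the absolute value is replaced by $\|\cdot\|_\mX$. We write $\cM_qg(x):=\sup_r[g]_{q,B_r(x)}$ and $\cM:=\cM_1$.

Fix a smooth radial $\hat\varphi$ supported in $\{\frac12\leq|\xi|\leq2\}$ with $\sum_j\hat\varphi(2^{-j}\xi)=1$ for $\xi\neq0$. For a Fourier multiplier $T$ with symbol $\mathfrak m$, define $k_j$ by $\hat k_j=\mathfrak m(2^j\cdot)\hat\varphi$, and put
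$$
\|T\|_*:=\sup_{j\in\mZ}\int|k_j(x)|(1+|x|)^\kappa\dif x.
$$
On periodic functions, multipliers act through Fourier series and annihilate constants.

\begin{lemma}\label{LeCZ}
For $q\geq q_1$ we have $\|Tg\|_q\preceq\|T\|_*\|g\|_q$. Moreover, if $g\in L^2(\mR^d)$, or if $g\in L^q_{loc}$ is periodic, then for every ball $B$,
\begin{align}\label{Osc}
\osc_q(Tg,B)\preceq\|T\|_*\sum_{n\geq0}2^{-n\kappa/4}[g]_{q,2^nB}.
\end{align}
\end{lemma}
\begin{proof}
Let $\|T\|_*=1$. By Fatou's lemma it is enough to treat the kernels $K=\sum_{|j|\leq J}2^{jd}k_j(2^j\cdot)$, uniformly in $J$. We have $\|\hat K\|_\infty\preceq1$, and $\|\nabla k_j\|_1\preceq1$ by Bernstein's inequality. Hence for $R\geq2$,
$$
\int_{|x|\geq R|z|}|K(x+z)-K(x)|\dif x\preceq\sum_j\big(2^j|z|\big)\wedge\big(2^j|z|R\big)^{-\kappa}\preceq R^{-\kappa/2}.
$$
This contains H\"ormander's condition, and the $L^q$-bound follows.

By scaling, let $B=B_1$. The $L^q$-bound controls the contribution of $g1_{16B}$ to \eqref{Osc}. For $n\geq5$ let $g_n=g1_{2^nB\setminus2^{n-1}B}$. For $|z|\leq2$, the last display and Young's inequality give
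$$
\|K*g_n(\cdot+z)-K*g_n\|_{L^q(B)}\preceq2^{-n\kappa/2}\|g_n\|_q\preceq2^{-n\kappa/2+nd/q}[g]_{q,2^nB}.
$$
Since $d/q\leq\kappa/4$, we obtain \eqref{Osc} by integrating in $z$ and summing in $n$.
\end{proof}

Let $T_\nu$ and $U_{\nu,\eps}$ be the multipliers with symbols
$$
\frac{\psi_\nu(\xi)}{|\xi|^\alpha}\quad\mbox{and}\quad\frac{|\xi|^\alpha}{\eps|\xi|^2+\psi_\nu(\xi)}.
$$
Thus $\cL^\nu=T_\nu\Delta^{\frac\alpha2}$. For stable-type measures, the $L^p$-bounds contained in the next lemma go back to \cite{Zh,CZ}.

\begin{lemma}\label{LeSym}
We have $\|T_\nu\|_*\preceq1$ for $\nu\in\bL$, and $\|U_{\nu,\eps}\|_*\preceq1$ for $\nu\in\bL_{non}$ and $\eps\geq0$. Under {\bf (H)}, $\|T_{\nu_\theta}-T_{\nu_{\theta'}}\|_*\preceq|\theta-\theta'|^\kappa$.
\end{lemma}
\begin{proof}
By dilation we need only consider $j=0$. For $T_\nu$ we have $k_0=-\cL^\nu\varphi_1$, where $\varphi_1=|D|^{-\alpha}\varphi$ is a Schwartz function. Let $|\zeta(x)|\leq(1+|x|)^\kappa$. Then $\int\zeta k_0=-\int\Phi\,\dif\nu$, where $\Phi(y):=\int\zeta\cJ_y\varphi_1$ satisfies
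$$
|\Phi(y)|\preceq|y|^2\wedge|y|^\kappa,\qquad|\nabla\Phi(y)|\preceq|y|\wedge|y|^\kappa.
$$
The first assertion follows from \eqref{Mom}.

Next split $\Phi$ by a smooth dyadic partition of unity. Under {\bf (H)}, the integral against $\nu_\theta-\nu_{\theta'}$ of the piece with $|y|\asymp r$ is at most $Cr^{2-\alpha}|\theta-\theta'|$ if $r\leq1$. If $r>1$, it is at most
$$
Cr^{\kappa-\alpha}\big(1\wedge r|\theta-\theta'|\big)\leq Cr^{2\kappa-\alpha}|\theta-\theta'|^\kappa.
$$
Summing over dyadic $r$ proves the last assertion.

For $U_{\nu,\eps}$ we have $k_0=\int_0^\infty P_t\varphi_2\dif t$, where $\varphi_2=|D|^\alpha\varphi$ and $P_t$ is the convolution semigroup generated by $\eps\Delta+\cL^\nu$. Put $s=(1+\eps)t$. Plancherel's theorem gives $\|P_t\varphi_2\|_2\preceq{\rm e}^{-cs}$. Since $|(\eps\Delta+\cL^\nu)(1+|x|^2)^\kappa|\preceq1+\eps$, we also have
$$
\int|P_t\varphi_2|(1+|x|)^{2\kappa}\dif x\preceq1+s.
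$$
Use the first bound for $|x|\leq{\rm e}^{c's}$, with $c'$ small, and the second elsewhere. This gives $\int|P_t\varphi_2|(1+|x|)^\kappa\dif x\preceq{\rm e}^{-c''s}$, which we integrate in $t$.
\end{proof}

Under {\bf (H)}, set $\bT g:=(T_{\nu_\theta}g)_{\theta\in\Theta}$. We apply Lemma \ref{LePar} on $\mR^d$, and on $B\times B$ to the functions $T_{\nu_\theta}g(x)-T_{\nu_\theta}g(x')$. This yields the following.

\begin{corollary}\label{CoT}
For $q\geq q_1$ and $g$ as in Lemma \ref{LeCZ},
$$
\|\bT g\|_{L^q(\mR^d;\mX)}\preceq\|g\|_q,\qquad\osc_q(\bT g,B)\preceq\sum_{n\geq0}2^{-n\kappa/4}[g]_{q,2^nB}.
$$
\end{corollary}

On a torus $\bT g$ has mean zero, so the second bound implies the periodic version of the first. For $u\in H^{\alpha,p}$ with $p\geq q_1$, the formula $\cL^\Sigma u(x)=\<\Sigma,\bT\Delta^{\frac\alpha2}u(x)\>$ defines $\cL^\Sigma u(x)$ for all $\Sigma$ at once, outside a single null set. In particular, $\sP_\cK$ and the Bellman operators of Section 5 are Lipschitz maps from $H^{\alpha,p}$ to $L^p$.

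\subsection{Second differences and viscosity inequalities}
For $0<\gamma\leq\gamma_1:=(\alpha\wedge(2-\alpha))/8$, put
$$
\omega_\gamma(r):=r^\gamma\vee r^{\alpha+\gamma},\qquad\alpha':=(\alpha-1)^++3\gamma<\alpha.
$$
Note that $\omega_\gamma(rs)\leq\omega_\gamma(r)\omega_\gamma(s)$. Let $\varrho$ be a smooth even probability density supported in $B_1$.

\begin{lemma}\label{LeDiff}
Let $R\in[1,\infty]$, and let $u$ be a continuous function with
\begin{align}\label{Gr}
|\cJ_hu(x)|\leq\omega_\gamma(|h|)(1+|x|)^\gamma,\ \ |x|\leq10R,\ h\in\mR^d.
\end{align}
After subtraction of an affine function, $|u(0)|\preceq1$ and
$$
|u(x+h)-u(x)|\preceq|h|^\gamma(1+|x|)^{\alpha'},\ \ |x|\leq R,\ |h|\leq1.
$$
\end{lemma}
\begin{proof}
The functions $u*\varrho-u=\frac12\int\cJ_yu\,\varrho(y)\dif y$ and $\nabla^2(u*\varrho)=\frac12\int\cJ_yu\,\nabla^2\varrho(y)\dif y$ are bounded on $B_1$. After subtracting the first order Taylor polynomial of $u*\varrho$ at $0$, we thus have $|u|\preceq1$ on $B_1$. The identity $u(2x)=2u(x)-u(0)+\cJ_xu(x)$ then gives $|u(x)|\preceq(1+|x|)^{1+\alpha'}$ for $|x|\leq10R$. Finally,
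$$
u(x+h)-u(x)=2^{-n}\big(u(x+2^nh)-u(x)\big)-\sum_{j=0}^{n-1}2^{-j-1}\cJ_{2^jh}u(x+2^jh).
$$
Choose $n$ with $1+|x|\leq2^n|h|<2(1+|x|)$, and estimate the sum by \eqref{Gr}.
\end{proof}

Let $w$ be continuous, with $|w(x)|\leq C(1+|x|)^\beta$ for some $\beta<\alpha$. We say that $\sP w\geq-c$ in an open set $O$ {\it in the viscosity sense} if
\begin{align}\label{Visc}
\sup_{\nu\in\bL_{non}}\Big\{\int_{|y|<r}\cJ_y\phi(x)\nu(\dif y)+\int_{|y|\geq r}\cJ_yw(x)\nu(\dif y)\Big\}\geq-c
\end{align}
whenever $\phi\in C^2$ and the maximum of $w-\phi$ over $\overline{B_r(x)}\subset O$ is attained at $x$. Viscosity sub- and supersolutions of Bellman equations are defined by the same substitution (cf. \cite{CS1}).

\begin{lemma}\label{LeStab}
Let $\sP w_k\geq-c_k$ in $O$ in the viscosity sense. Suppose that $c_k\to c$, that $w_k\to w$ locally uniformly in $\mR^d$, and that
$$
|w_k(x)|\leq C(1+|x|)^\beta+\eps_kR_k^\alpha1_{|x|\geq R_k}
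$$
with $\beta<\alpha$, $\eps_k\to0$ and $R_k\to\infty$. Then $\sP w\geq-c$ in $O$ in the viscosity sense.
\end{lemma}
\begin{proof}
Take $\phi,x,r$ as in the definition. By adding $\eps|\cdot-x|^2$ to $\phi$ we may assume that the maximum is strict. Then $w_k-\phi$ has maximum points $x_k\to x$, and we write \eqref{Visc} for $w_k$ at $x_k$ with radius $r/2$. By \eqref{Mom} and the growth assumption, the integrals converge uniformly in $\nu$. It remains to use $\cJ_yw(x)\leq\cJ_y\phi(x)$ for $r/2\leq|y|<r$.
\end{proof}

\section{A Liouville theorem and the Evans--Krylov estimate}

The following notion records the only feature of a translation invariant Bellman equation that we use.

\begin{definition}\rm
A continuous function $u$ is called {\it admissible} if for all $h,h'\in\mR^d$ the function
$$
u^{h,h'}:=\tfrac12\big(u(\cdot+h)+u(\cdot+h')\big)-u
$$
grows with an exponent less than $\alpha$ and satisfies $\sP u^{h,h'}\geq0$ in $\mR^d$ in the viscosity sense.
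\end{definition}

Admissibility is preserved by translations, dilations, multiplication by positive constants and addition of affine functions. Lemmas \ref{LeDiff} and \ref{LeStab} give the following compactness property. If admissible functions satisfy \eqref{Gr} with $R=\infty$, up to a fixed factor, then modulo affine functions a subsequence converges locally uniformly to an admissible function.

\begin{lemma}\label{LeSMP}
If $\sP w\geq0$ in $\mR^d$ in the viscosity sense and $w$ attains its supremum, then $w$ is constant.
\end{lemma}
\begin{proof}
Otherwise take $x_0$ outside the closed set where $w$ is maximal. Let $z$ be a nearest point of that set, and let $e=(x_0-z)/|x_0-z|$. If $s$ is small, then for each $y\in\Gamma_{e,s}$ one of the points $z\pm y$ is closer to $x_0$ than $z$ is. By compactness, $\cJ_yw(z)\leq-\eps<0$ on $\Gamma_{e,s}$. Also $\cJ_yw(z)\leq0$ for all $y$. In view of \eqref{Cone}, this contradicts \eqref{Visc} with constant $\phi$ and $r=c_0s$.
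\end{proof}

\begin{theorem}\label{Liou}
There are $0<\eta_0\leq\gamma_0\leq\gamma_1$, depending only on $d,\alpha,\Lambda$, with the following property. An admissible function $u$ is affine if, for some $C$, one of the following bounds holds for all $x$ and all $h\neq0$:
\begin{enumerate}[(i)]
\item $|\cJ_hu(x)|\leq C\omega_\gamma(|h|)$, where $0<\gamma\leq\gamma_0$;
\item $|\cJ_hu(x)|\leq C|h|^\alpha(1+|x|/|h|)^{\eta_0}$.
\end{enumerate}
\end{theorem}
\begin{proof}
There are three steps.

\medskip\noindent
(1) {\it Under {\rm (i)}, $u$ is concave.} Suppose that
$$
S:=\sup_{x,h}\cJ_hu(x)/\omega_\gamma(|h|)>0.
$$
Take a maximizing sequence $(x_k,r_ke_k)$ with $|e_k|=1$ and $e_k\to e$, and let $v_k=u(x_k+r_k\cdot)/\omega_\gamma(r_k)$. These functions satisfy (i), and $\cJ_hv_k\leq S\omega_\gamma(|h|)$. By compactness we obtain an admissible $v$ with
$$
\cJ_hv\leq S\omega_\gamma(|h|)\ \mbox{ for all }h,\qquad\cJ_ev(0)=S.
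$$
Thus $\cJ_ev=2v^{e,-e}$ attains its supremum, and Lemma \ref{LeSMP} gives $\cJ_ev\equiv S$. But then
$$
\cJ_{2e}v=\cJ_ev(\cdot+e)+2\cJ_ev+\cJ_ev(\cdot-e)=4S>2^{\alpha+\gamma}S,
$$
a contradiction. Hence $S\leq0$ and $u$ is concave.

\medskip\noindent
(2) {\it Under {\rm (i)}, $u$ is affine.} Adding an affine function, we may assume that the convex function $v=-u$ satisfies $v\geq0=v(0)$. Put
$$
V(r):=\max_{|y|\leq r}\cJ_yv(0),\qquad t_k:=2^{-k\alpha}V(2^k).
$$
Then $0\leq v\leq V(r)$ on $\overline{B_r}$. By convexity, the Lipschitz constant of $v$ on $\overline{B_r}$ is at most $V(2r)/r$.

The even convex function $y\mapsto\cJ_yv(0)$ attains its maximum over $\overline{B_{c_0s}}$ at some point $c_0se$ with $|e|=1$. Its subgradients there are nonnegative multiples of $e$. Hence it is at least $V(c_0s)$ on $\Gamma_{e,s}$, and \eqref{Cone} gives
\begin{align}\label{Low}
\int_{c_0s\leq|y|\leq s}\cJ_yv(0)\nu(\dif y)\geq c_0s^{-\alpha}V(c_0s),\ \ s>0,\ \nu\in\bL_{non}.
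\end{align}

Now let $R=2^n$ and $A=V(2R)/R^2$. The function $v-A|\cdot|^2$ attains its maximum over $\overline{B_{2R}}$ at a point $z$ with $|z|\leq R$. Consequently
$$
\cJ_yv(z)\leq2A|y|^2\ \ (|y|\leq R),\qquad|\cJ_yv(z)-\cJ_yv(0)|\leq\frac{2RV(4|y|)}{|y|}\ \ (|y|>R).
$$
The function $w=v(\cdot+z)-v$ is a translate of $u^{-z,-z}$, so $\sP w\geq0$. On $\overline{B_R}$ it lies below $v(z)+A(|\cdot+z|^2-|z|^2)$, with equality at $0$. Thus \eqref{Visc} yields, for every $r<R$,
$$
\inf_{\nu\in\bL_{non}}\int_{r\leq|y|\leq R}\cJ_yv(0)\nu(\dif y)\preceq AR^{2-\alpha}+\sum_{k>n}2^{n-k}t_k\preceq\sum_{k>n}2^{n-k}t_k.
$$
We bound the left side from below by summing \eqref{Low} over dyadic $s$, and let $r\to0$. Since $t_k\preceq t_{n+1}$ for $n-n_0<k\leq n$, we arrive at
\begin{align}\label{Hole}
\sum_{k\leq n}t_k\leq C_0\sum_{k>n}2^{n-k}t_k,\qquad C_0=C_0(d,\alpha,\Lambda).
\end{align}

By (i), $Z:=\sum_{k\geq0}2^{-2\gamma_0k}t_k$ is finite. Multiplying \eqref{Hole} by $2^{-2\gamma_0n}$ and summing over $n\geq0$, we get
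$$
\frac{Z}{1-2^{-2\gamma_0}}\leq C_0Z\sum_{i\geq1}2^{-i(1-2\gamma_0)}\leq3C_0Z.
$$
For $\gamma_0$ small this forces $Z=0$, that is, $v=0$.

\medskip\noindent
(3) Suppose that no $\eta_0$ works in (ii). Then there are $\eta_k\to0$ and admissible functions $u_k$ that satisfy (ii) with exponent $\eta_k$ and best constant $C=1$. Choose $(x_k,r_ke_k)$, $|e_k|=1$, at which the ratio of the two sides of (ii) is at least $\frac12$, and set
$$
v_k:=r_k^{-\alpha}(1+|x_k|/r_k)^{-\eta_k}u_k(x_k+r_k\cdot).
$$
Then $|\cJ_{e_k}v_k(0)|\geq\frac12$ and
$$
|\cJ_hv_k(x)|\leq|h|^\alpha\Big(1+\frac{1+|x|}{|h|}\Big)^{\eta_k}.
$$
For large $k$ this implies \eqref{Gr} with $\gamma=\gamma_0$, up to a fixed factor. A limit $v$ is admissible, is not affine, and satisfies $|\cJ_hv|\leq|h|^\alpha\leq\omega_{\gamma_0}(|h|)$. This contradicts step (2).
\end{proof}

We can now prove the Evans--Krylov theorem for the whole class $\bL_{non}$.

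\begin{theorem}\label{EK}
Let $\gamma\in(0,\gamma_0]$ with $\alpha+\gamma\neq1$. Let $(\nu^a)$ be any family in $\bL_{non}$, and let $f^a\in C^\gamma(B_1)$. Suppose that the bounded function $u\in C^\gamma(\mR^d)$ is a viscosity solution of
$$
\inf_a\{\cL^{\nu^a}u+f^a\}=0\ \mbox{ in }B_1.
$$
Then, with $C=C(d,\alpha,\Lambda,\gamma)$,
$$
\|u\|_{C^{\alpha+\gamma}(B_{1/2})}\leq C\Big(\|u\|_{C^\gamma(\mR^d)}+\sup_a[f^a]_{C^\gamma(B_1)}\Big).
$$
\end{theorem}
\begin{proof}
We may assume that the bracket on the right is at most $1$.

\medskip\noindent
(1) With $s=|h|\vee|h'|$, we claim that
\begin{align}\label{Sub}
\sP u^{h,h'}\geq-s^\gamma\ \mbox{ in $B_{1-s}$ in the viscosity sense.}
\end{align}
We argue as in \cite[Section 5]{CS1}. Let $\overline u_\eps$ and $\underline u_\eps$ be the sup- and inf-convolutions of $u$. They converge uniformly to $u$. On compact subsets of $B_1$ they are a subsolution and a supersolution, up to a uniform error $o(1)$. Each of the three terms of
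$$
w_\eps:=\tfrac12\overline u_\eps(\cdot+h)+\tfrac12\overline u_\eps(\cdot+h')-\underline u_\eps
$$
is semiconvex. If a $C^2$ function touches $w_\eps$ from above at $x$, each term is therefore touched at $x$ by paraboloids from both sides, and the three inequalities hold there classically. Choose $a$ with $\cL^{\nu^a}\underline u_\eps(x)+f^a(x)\leq o(1)$. For this $a$ we also have $(\cL^{\nu^a}\overline u_\eps+f^a)(x+h)\geq-o(1)$, and likewise at $x+h'$. Hence $\cL^{\nu^a}w_\eps(x)\geq-s^\gamma-o(1)$, and Lemma \ref{LeStab} gives \eqref{Sub}.

\medskip\noindent
(2) For $\eps>0$ the quantity
$$
N:=\sup_{x\in B_1,\,h\neq0}\frac{(1-|x|)^\alpha|\cJ_hu(x)|}{|h|^{\alpha+\gamma}+\eps|h|^\gamma}
$$
is finite. It suffices to prove $N\leq C(d,\alpha,\Lambda,\gamma)$. Indeed, we then let $\eps\to0$ and use the characterization of H\"older spaces by second differences.

If this fails, there are equations, solutions $u_k$ and numbers $\eps_k$ for which $N_k\to\infty$. Choose $(x_k,r_ke_k)$ at which the quotient is at least $N_k/2$, and put $d_k=1-|x_k|$. Since $|\cJ_hu_k|\leq2|h|^\gamma$, we have $R_k:=d_k/(20r_k)\to\infty$. Define
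$$
v_k:=\frac{u_k(x_k+r_k\cdot)}{A_k},\qquad A_k:=N_kd_k^{-\alpha}\big(r_k^{\alpha+\gamma}+\eps_kr_k^\gamma\big).
$$
Then $|\cJ_{e_k}v_k(0)|\geq\frac12$, and
$$
|\cJ_hv_k(x)|\leq4\omega_\gamma(|h|)\ \ (|x|\leq10R_k),\qquad[v_k]_{C^\gamma(\mR^d)}\preceq R_k^\alpha/N_k.
$$
Let $\tilde v_k$ be $v_k$ minus the affine function of Lemma \ref{LeDiff}. A subsequence converges locally uniformly to a function $v$ that is not affine and satisfies $|\cJ_hv|\leq4\omega_\gamma(|h|)$.

Fix $h,h'$. The function $\tilde v_k^{h,h'}$ differs from $v_k^{h,h'}$ by a constant and is bounded at $0$ uniformly in $k$. Hence
$$
|\tilde v_k^{h,h'}(x)|\leq C_{h,h'}\Big((1+|x|)^{\alpha'}+N_k^{-1}R_k^\alpha1_{|x|\geq R_k/2}\Big).
$$
By \eqref{Sub}, $\sP\tilde v_k^{h,h'}\geq-C_{h,h'}/N_k$ in $B_{R_k}$ for large $k$. Lemma \ref{LeStab} shows that $v$ is admissible, contrary to Theorem \ref{Liou}(i).
\end{proof}

\section{Barriers for $L^q$-data}

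From now on we assume {\bf (H)}. Viscosity inequalities are stable under errors that are small in $L^\infty$, whereas in Section 5 the errors will only be small in $L^q$. The auxiliary results of this section convert the second kind of error into the first. They play the part that the Aleksandrov estimate plays in \cite{Ca}.

\subsection{A smooth equation with small BMO data}

\begin{lemma}\label{LeRho}
There is a $1$-Lipschitz function $\rho:C(\Theta)\to\mR$ with
$$
\sup_{\Sigma\in\cK}\<\Sigma,F\>-1\leq\rho(F)\leq\sup_{\Sigma\in\cK}\<\Sigma,F\>
$$
and with the following property. For each $A\in\mX$ there is $\Sigma_A\in\cK$ such that for all $F\in\mX$ and $\delta>0$,
\begin{align}\label{Tay}
|\rho(F)-\rho(A)-\<\Sigma_A,F-A\>|\leq\delta\|F-A\|_\mX+C_\delta\|F-A\|_\mX^2,
\end{align}
where $C_\delta$ depends only on $\delta,\alpha,\Theta$.
\end{lemma}
\begin{proof}
Let $(e_n)_{n\geq1}$ be dense in the unit ball of $C(\Theta)$. For a signed measure $\sigma$ put $Q(\sigma)=\sum_n2^{-n}\<\sigma,e_n\>^2$. Define
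$$
\rho(F):=\max_{\Sigma\in\cK}\big(\<\Sigma,F\>-Q(\Sigma)\big),
$$
and let $\Sigma_F$ be a maximizer. Only \eqref{Tay} needs proof.

Put $\sigma=\Sigma_F-\Sigma_A$ and $G=\<\sigma,F-A\>$. The expression inside the absolute value in \eqref{Tay} lies between $0$ and $G$. Adding the first order conditions for the two maxima over the convex set $\cK$ gives $2Q(\sigma)\leq G$. By the Arzel\`a--Ascoli theorem, finitely many $e_n$ form a $\delta/4$-net, in the supremum norm, for the unit ball of $\mX$. Therefore
$$
G\leq\big(\tfrac\delta2+C_\delta Q(\sigma)^{1/2}\big)\|F-A\|_\mX\leq\tfrac\delta2\|F-A\|_\mX+\tfrac12G+C'_\delta\|F-A\|^2_\mX,
$$
and \eqref{Tay} follows.
\end{proof}

Let $\mT=(\mR/4\mZ)^d$. The next lemma is where the supremum over the parameter is most important.

\begin{lemma}\label{LeBMO}
Let $\phi$ be periodic with $\|\phi\|_{BMO}+\|\phi\|_{L^1(\mT)}\leq1$. There is a periodic $w$ with $\|w\|_{C^{\alpha/2}}\leq C$ such that, in the sense of distributions,
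$$
\cL^\Sigma w\leq C-\phi\ \mbox{ for all }\Sigma\in\cK.
$$
\end{lemma}
\begin{proof}
Let $Y$ be the Banach space of periodic BMO functions with mean zero, with the BMO norm $\|\cdot\|$. Fix $q>q_1\vee\frac d{2-\alpha}$. For $\eps,\tau>0$, consider the equation
\begin{align}\label{Aux}
\eps|D|^{2-\alpha}g+\rho(\bT g)+\tau\phi={\rm const},\ \ g\in Y.
\end{align}

\noindent
(1) {\it There are $\eta,\tau>0$ such that for no $\eps>0$ does \eqref{Aux} have a solution with $\|g\|=\eta$.}

Let $g$ be a solution and $F=\bT g$. Apply Corollary \ref{CoT} to $g-g_B$ and use the John--Nirenberg inequality. This gives $\osc_{2q}(F,B)\preceq\|g\|$ for every ball $B$. Now fix $B$ and put $A=F_B$. Then
$$
[F-A]_{2q,2^nB}\preceq(n+1)\|g\|,\ \ n\geq0.
$$
By \eqref{Tay}, the periodic function $E:=\rho(F)-\rho(A)-\<\Sigma_A,F-A\>$ satisfies
$$
[E]_{q,2^nB}\preceq(n+1)^2\big(\delta\|g\|+C_\delta\|g\|^2\big).
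$$
With $\nu=\nu_{\Sigma_A}\in\bL_{non}$, equation \eqref{Aux} reads $(\eps|D|^{2-\alpha}+T_\nu)g={\rm const}-E-\tau\phi$. Hence
$$
g=-U_{\nu,\eps}\big(E+\tau(\phi-\phi_B)\big).
$$
We estimate $\osc_q(g,B)$ by Lemmas \ref{LeCZ} and \ref{LeSym}, and take the supremum over $B$. The result is
$$
\|g\|\leq C_1\big(\delta\|g\|+C_\delta\|g\|^2+\tau\big),
$$
with $C_1$ independent of $\eps$ and $\delta$. Choose $\delta=\frac1{4C_1}$, $\eta=\frac1{4C_1C_\delta}$ and $\tau=\frac\eta{4C_1}$. Then $\|g\|=\eta$ would imply $\eta\leq\frac34\eta$.

\medskip\noindent
(2) Define $\cF g:=-\eps^{-1}|D|^{\alpha-2}(\rho(\bT g)+\tau\phi)$. The map $g\mapsto\rho(\bT g)$ is Lipschitz from $Y$ to $L^q(\mT)$, and $|D|^{\alpha-2}$ is compact from $L^q(\mT)$ to $C(\mT)$. Thus $\cF$ is a continuous compact map on $Y$.

A solution of $g=t\cF g$ with $t\in(0,1]$ solves \eqref{Aux} with $\eps/t$ in place of $\eps$. By step (1) there is no such solution on the sphere $\|g\|=\eta$. The Leray--Schauder degree of $I-\cF$ on the ball $\|g\|<\eta$ is therefore $1$, and \eqref{Aux} has a solution $g_\eps$ in that ball.

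Averaging over $\mT$ shows that the constant in \eqref{Aux} is bounded uniformly in $\eps$. Hence for every $\Sigma\in\cK$,
$$
T_{\nu_\Sigma}g_\eps\leq\rho(\bT g_\eps)+1\leq C-\tau\phi-\eps|D|^{2-\alpha}g_\eps.
$$
Let $g$ be a weak limit point of $g_\eps$ in $L^q(\mT)$ as $\eps\to0$. Then $T_{\nu_\Sigma}g\leq C-\tau\phi$. Take $w=-\tau^{-1}|D|^{-\alpha}g$, which is bounded in $C^{\alpha/2}$ by Sobolev's embedding.
\end{proof}

\subsection{From BMO to $L^q$}

\begin{lemma}\label{LeStep}
There is $C_2\geq2$ with the following property. Let $E$ be compact with $|E|\leq s$, where $s>0$. Then there is a compact set $E'$, lying within distance $C_2s^{1/d}$ of $E$, and there is $\zeta\in C_c^\infty$ supported in $E'$, such that
$$
|E'|\leq C_2s,\qquad|\zeta|\leq C_2s^{\alpha/d},\qquad\sP_\cK\zeta\leq-1_E+\tfrac121_{E'}.
$$
\end{lemma}
\begin{proof}
Let $\delta\in(0,\frac12)$. Choose an open set $O\supset E\cup\{\cM1_E>\delta\}$ with $|O|\preceq s/\delta$, and decompose it into closed Whitney cubes $Q$. The cubes $Q^*=\frac98Q$ lie in $O$ and have bounded overlap. Only finitely many $Q$ meet $E$. Since a fixed dilate of $Q$ meets $O^c$, we have $|E\cap Q|\preceq\delta|Q|$.

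Take a cube $Q$ that meets $E$, and rescale so that $Q=[-\frac12,\frac12]^d$. Let $G$ be a periodic open set containing $E\cap Q$, with measure at most $C\delta$ in each period cell. Put
$$
\phi:=\log^+(\cM1_G/\delta).
$$
Coifman and Rochberg \cite{CR} proved that $\|\log\cM f\|_{BMO}\leq C(d)$ whenever $0<\cM f<\infty$ a.e. Hence $\|\phi\|_{BMO}\preceq1$. The weak $(1,1)$ inequality gives $\|\phi\|_{L^1(\mT)}\preceq1$. Also $\phi\geq0$, and $\phi=\log\frac1\delta$ on $G$. Lemma \ref{LeBMO} and a fine mollification thus provide a smooth periodic $w$ with
$$
\|w\|_{C^{\alpha/2}}\leq C,\qquad\sP_\cK w\leq C-1_{E\cap Q}\log\tfrac1\delta.
$$
After subtracting a constant we have $w\leq0$.

Let $0\leq\chi\leq1$ be smooth, equal to $1$ on $Q$ and supported in $Q^*$. Put $\zeta_Q=\chi w/\log\frac1\delta$. Since $1+\frac\alpha2>\alpha$, the last two terms in \eqref{Prod} for the product $\chi w$ are bounded. Outside $Q^*$ we have $\sP_\cK\zeta_Q\leq0$, because $\zeta_Q\leq0$. Back in the original scale, we have shown that
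$$
\sP_\cK\zeta_Q\leq-1_{E\cap Q}+\frac{C}{\log(1/\delta)}1_{Q^*},\qquad|\zeta_Q|\leq C|Q|^{\alpha/d}1_{Q^*},
$$
with $C$ independent of $\delta$. Let $\zeta=\sum\zeta_Q$ and $E'=\bigcup Q^*$, both taken over the cubes that meet $E$. By the bounded overlap, it suffices to fix $\delta$ small.
\end{proof}

\begin{proposition}\label{PrBar}
There is $q_2<\infty$ such that the following holds for $q\geq q_2$. Let $f\in C_c(\mR^d)$, and let $N$ be the closed $1$-neighbourhood of its support. Then there is $\zeta\in C_c^\infty(\mR^d)$ with
$$
|\zeta|\leq C\|f\|_q1_N,\qquad\sP_\cK\zeta\leq-|f|+C\|f\|_q1_N.
$$
\end{proposition}
\begin{proof}
Choose $\beta\in(0,\alpha/d]$ with $C_2^\beta\leq\frac32$. Let $E\subset{\rm supp}f$ be compact with $|E|\leq s\leq1$. Starting from $E_0=E$, apply Lemma \ref{LeStep} repeatedly. This gives sets $E_{j+1}=E_j'$ with $|E_j|\leq C_2^js$, and functions $\zeta_j$. Stop at the first $J\geq0$ with $C_2^Js>s_0$. Here $s_0\in(0,1)$ is a constant, so small that the displacements $C_2(C_2^js)^{1/d}$, $j<J$, sum to at most $1$. Then $E_0,\dots,E_J\subset N$. The function $\zeta_E:=\sum_{j<J}2^{-j}\zeta_j$ satisfies
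$$
|\zeta_E|\preceq\sum_{j<J}2^{-j}(C_2^js)^\beta1_N\preceq s^\beta1_N,\qquad
\sP_\cK\zeta_E\leq-1_E+2^{-J}1_{E_J}\leq-1_E+Cs^\beta1_N.
$$

Now let $\|f\|_q=1$ with $q\geq q_2:=2/\beta$. The compact sets $E^n=\{|f|\geq2^n\}$ have measure at most $2^{-nq}$, and they are empty for large $n$. Since $|f|\leq1_N+\sum_{n\geq0}2^{n+1}1_{E^n}$, we may take $\zeta=\sum_n2^{n+1}\zeta_{E^n}$.
\end{proof}

For the rest of the paper we fix
\begin{align}\label{q}
q:=2q_1\vee q_2\vee\frac d{\eta_0}.
\end{align}

\begin{corollary}\label{CoMax}
Let $p>q$ and $w\in H^{\alpha,p}$. For all $c\in\mR$ and $\lambda>0$,
\begin{align}
c&\leq C\|(1+|x|)^{-\alpha/2}w\|_\infty+C\|(c-\sP_\cK w)^+\|_{L^q(B_2)},\label{Max}\\
\lambda\|w^+\|_p&\leq C\|(\lambda w-\sP_\cK w)^+\|_p.\label{Res}
\end{align}
\end{corollary}
\begin{proof}
By density we may assume $w\in C_c^\infty$.

For \eqref{Max}, let $f$ be the product of $(c-\sP_\cK w)^+$ and a cutoff that equals $1$ on $B_1$ and is supported in $B_2$. Let $\zeta$ be given by Proposition \ref{PrBar}. Then $v=w-\zeta$ satisfies $\sP_\cK v\geq c-C\|f\|_q$ in $B_1$. Put $t=\|(1+|x|)^{-\alpha/2}v\|_\infty$. The maximum of $v-16t|\cdot|^2$ over $\overline{B_1}$ is attained at some $x$ with $|x|\leq\frac12$. At this point $\cJ_yv(x)\leq Ct(|y|^2\wedge|y|^{\alpha/2})$, so $\sP_\cK v(x)\leq Ct$. This proves \eqref{Max}.

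For \eqref{Res} we may take $\lambda=1$ by dilation. Let $f=(w-\sP_\cK w)^+$. Since $\cM_q$ is bounded on $L^p$, it is enough to show that $\cM_qf(0)\leq1$ implies $w(0)\leq C$.

Let $W=(R^2+|x|^2)^{d/(2q)}$. By \eqref{Mom} we have $\sP W\leq CR^{-\alpha}W$, and we fix $R\geq1$ with $\sP W\leq W/2$. Split $f=\sum_{z\in\mZ^d}f_z$ by a partition of unity at scale $1$, so that $\|f_z\|_q\preceq W(z)$. The sum $\zeta$ of the corresponding barriers is locally finite, and
$$
|\zeta|\leq C_3W,\qquad\sP_\cK\zeta\leq-f+C_3W.
$$
The function $v=w-\zeta-4C_3W$ tends to $-\infty$ at infinity and satisfies $v-\sP_\cK v\leq0$. At a maximum point $\sP_\cK v\leq0$, so $v\leq0$ everywhere. Hence $w(0)\leq5C_3W(0)$.
\end{proof}

\section{$L^p$-maximal solution of the nonlocal Bellman equation}

Let $a$ range over a countable set. We make the following assumption on the coefficients.
\begin{itemize}
\item[{\bf (H$_\Sigma$)}] $\Sigma^a_x\in\cK$ for all $a$ and all $x\in\mR^d$, and
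$$
\hbar(\delta):=\sup_a\sup_{|x-z|\leq\delta}\ \sup_{\|F\|_\mX\leq1}|\<\Sigma^a_x-\Sigma^a_z,F\>|\to0\ \mbox{ as }\delta\to0.
$$
\end{itemize}
The dual norm of $\mX$ metrizes weak convergence of probability measures on $\Theta$. So {\bf (H$_\Sigma$)} asks for uniform continuity in the weak topology, uniformly in $a$, with no rate. The main result of the paper is the following.

\begin{theorem}\label{Main}
There is $p_0=p_0(d,\alpha,\Lambda,\Theta)<\infty$ with the following property. Assume {\bf (H)} and {\bf (H$_\Sigma$)}. Let $p\in(p_0,\infty)$ and $\lambda>0$, and let $f^a$ be measurable functions with $\bar f:=\sup_a|f^a|\in L^p$. Then there is a unique $u\in H^{\alpha,p}$ such that
\begin{align}\label{Eq}
\sB u(x):=\inf_a\big\{\cL^{\Sigma^a_x}u(x)+f^a(x)\big\}=\lambda u(x)\ \mbox{ for a.e. }x\in\mR^d.
\end{align}
Moreover, with $C=C(d,\alpha,\Lambda,\Theta,p,\hbar)$,
\begin{align}\label{Est}
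\lambda\|u\|_p+\|u\|_{\alpha,p}\leq C(1+\lambda^{-1})\|\bar f\|_p.
\end{align}
\end{theorem}

\subsection{Case of constant coefficients}

\begin{theorem}\label{ThConst}
Let $\emptyset\neq\cA\subset\cK$ and $Iu:=\inf_{\Sigma\in\cA}\cL^\Sigma u$. For every $p\in(q,\infty)$ there is $C=C(d,\alpha,\Lambda,\Theta,p)$ such that
$$
C^{-1}\|\Delta^{\frac\alpha2}u\|_p\leq\|Iu\|_p\leq C\|\Delta^{\frac\alpha2}u\|_p,\ \ u\in H^{\alpha,p}.
$$
\end{theorem}
\begin{proof}
The upper bound follows from Corollary \ref{CoT}. For the lower bound we may assume $u\in C_c^\infty$. Put $g=\Delta^{\frac\alpha2}u$ and $f=Iu$; both are continuous. We claim that for every $\eps>0$ there is $\delta>0$, independent of $u$, $\cA$ and $(\nu_\theta)$, such that
\begin{align}\label{Claim}
\cM_qg(0)\leq1,\ \ \cM_qf(0)\leq\delta\quad\Longrightarrow\quad\osc_1(g,B_1)\leq\eps.
\end{align}
By translation, dilation and positive homogeneity, \eqref{Claim} gives
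$$
g^\#(x):=\sup_r\osc_1(g,B_r(x))\leq\eps\cM_qg(x)+\eps\delta^{-1}\cM_qf(x).
$$
The Fefferman--Stein inequality $\|g\|_p\preceq\|g^\#\|_p$ and the maximal theorem then yield $\|g\|_p\leq C\eps\|g\|_p+C_\eps\|f\|_p$, and we choose $\eps$ small.

Suppose that \eqref{Claim} fails for some $\eps$. Then there are families satisfying {\bf (H)}, sets $\cA_k\subset\cK_k$ and functions $u_k\in C_c^\infty$ such that
$$
\cM_qg_k(0)\leq1,\qquad f_k\to0\mbox{ in }L^q_{loc},\qquad\osc_1(g_k,B_1)>\eps.
$$
We reach a contradiction in three steps.

\medskip\noindent
(1) {\it Modulo affine functions, a subsequence of $u_k$ tends to zero.} For $|e|=1$, the function with Fourier transform $2(1-\cos e\cdot\xi)|\xi|^{-\alpha}$ is a second difference of the Riesz kernel (a logarithm if $d=\alpha=1$). It is locally in $L^{q/(q-1)}$ and is $O(|x|^{\alpha-2-d})$ at infinity. By scaling and H\"older's inequality,
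\begin{align}\label{Second}
|\cJ_hu_k(x)|\preceq|h|^\alpha\sum_{n\geq0}2^{n(\alpha-2)}[g_k]_{q,B_{2^n|h|}(x)}\preceq|h|^\alpha\Big(1+\frac{|x|}{|h|}\Big)^{d/q}.
\end{align}
Since $d/q\leq\eta_0$, Lemma \ref{LeDiff} applies with $\gamma=\gamma_0$. Thus there are functions $\tilde u_k$, differing from $u_k$ by affine functions, that converge locally uniformly along a subsequence to some $u_\infty$.

Fix $h,h'$ and $R$. Choosing at each point a nearly optimal $\Sigma\in\cA_k$ for $u_k$, we see that
$$
\sP_{\cK_k}\tilde u_k^{h,h'}\geq\tfrac12\big(f_k(\cdot+h)+f_k(\cdot+h')\big)-f_k.
$$
The right side tends to $0$ in $L^q_{loc}$. We cut it off outside $B_R$ and apply Proposition \ref{PrBar}. This gives $\zeta_k\in C_c^\infty$ with $\|\zeta_k\|_\infty\to0$ and, uniformly in $B_R$,
$$
\sP(\tilde u_k^{h,h'}-\zeta_k)\geq\sP_{\cK_k}\tilde u_k^{h,h'}-\sP_{\cK_k}\zeta_k\geq-o(1).
$$
By Lemma \ref{LeStab}, $u_\infty$ is admissible. By \eqref{Second} and Theorem \ref{Liou}(ii), it is affine. Subtracting it, we may assume that $\tilde u_k\to0$ locally uniformly.

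\medskip\noindent
(2) {\it Strong convergence for one linear operator.} Write $u_k=s_k+v_k$ with $s_k=u_k*\varrho$. Then $v_k=\tilde u_k-\tilde u_k*\varrho$ tends to $0$ locally uniformly, and $|v_k|\preceq(1+|x|)^{d/q}$ by \eqref{Second}. Therefore
\begin{align}\label{vk}
\|(1+|x|)^{-\alpha/2}v_k\|_\infty\to0.
\end{align}
Furthermore, $\nabla(\tilde u_k*\varrho)$ tends to $0$ in $C^2_{loc}$ and is bounded by $C(1+|x|)^{\alpha'}$. Since $\nabla\cL^\nu s_k=\cL^\nu\nabla(\tilde u_k*\varrho)$, we obtain from \eqref{Mom} that
\begin{align}\label{sk}
|\nabla\Delta^{\frac\alpha2}s_k|+\sup_{\nu\in\bL}|\nabla\cL^\nu s_k|\to0\ \mbox{ locally uniformly.}
\end{align}

Put $c_k=\inf_{\Sigma\in\cA_k}\cL^\Sigma s_k(0)$. By \eqref{sk},
$$
c_k-\sP_{\cK_k}(-v_k)\leq f_k+o(1)\ \mbox{ on }B_2.
$$
Hence \eqref{Max} and \eqref{vk} give $\limsup c_k\leq0$. Choose $\Sigma_k\in\cA_k$ with $\cL^{\Sigma_k}s_k(0)\leq c_k+1/k$, let $\nu_k\in\bL_{non}$ be the corresponding L\'evy measure, and put $b_k=\cL^{\nu_k}v_k$. On each compact set,
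$$
b_k\geq f_k-\cL^{\nu_k}s_k\geq f_k-o(1).
$$
So $b_k^-\to0$ in $L^1_{loc}$. For $0\leq\chi\in C_c^\infty$ we also have
$$
\int b_k\chi=\int v_k\cL^{\nu_k}\chi\to0,
$$
by \eqref{vk} and the bound $\int(1+|x|)^{\alpha/2}|\cL^{\nu_k}\chi|\leq C_\chi$. Consequently $b_k\to0$ in $L^1_{loc}$.

\medskip\noindent
(3) {\it Conclusion.} We have $b_k=T_{\nu_k}g_k-\varrho*T_{\nu_k}g_k$. For $R\geq1$, \eqref{Osc} therefore gives
$$
[b_k]_{q,B_R}\preceq\osc_q(T_{\nu_k}g_k,B_{2R})\preceq1.
$$
By interpolation, $b_k\to0$ in $L^{q/2}_{loc}$. Since $\Delta^{\frac\alpha2}v_k=U_{\nu_k,0}b_k$ and $q/2\geq q_1$, another use of \eqref{Osc} yields
$$
\osc_{q/2}(\Delta^{\frac\alpha2}v_k,B_1)\preceq\sum_{n\geq0}2^{-n\kappa/4}[b_k]_{q/2,B_{2^n}}\to0.
$$
Together with \eqref{sk} this shows that $\osc_1(g_k,B_1)\to0$, a contradiction.
\end{proof}

\subsection{Freezing the coefficients}
We use the continuous family of freezing functions of \cite[Section 3.2]{CZ}. Put $I_zu:=\inf_a\cL^{\Sigma^a_z}u$, and from now on let $Iu(x):=I_xu(x)$. Set
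$$
\cN u(x):=\sup_{y\neq0}\frac{|u(x+y)-u(x)|}{|y|^{\alpha/2}}.
$$
We need the following estimate of Mikulevi\v cius and Pragarauskas, quoted in \cite[Lemma 2.4]{CZ}:
\begin{align}\label{MP}
\|\cN u\|_p\preceq\|\Delta^{\frac\alpha4}u\|_p,\ \ p>2d/\alpha.
\end{align}

\begin{lemma}\label{LeFr}
Assume {\bf (H)} and {\bf (H$_\Sigma$)}, and let $p>q$. With a constant that also depends on $\hbar$,
$$
\|\Delta^{\frac\alpha2}u\|_p\leq C\big(\|Iu\|_p+\|u\|_p\big),\ \ u\in H^{\alpha,p}.
$$
\end{lemma}
\begin{proof}
Let $u\in C_c^\infty$ and $g=\Delta^{\frac\alpha2}u$. Take $0\leq\chi\in C_c^\infty(B_\delta)$ with $\|\chi\|_p=1$, and put $\chi_z=\chi(\cdot-z)$. By \eqref{Prod}, for every $\nu\in\bL$,
$$
|\cL^\nu(\chi_zu)-\chi_z\cL^\nu u|(x)\leq E_z(x):=C_\delta\frac{|u(x)|+\cN u(x)}{(1+|x-z|)^{\alpha/2}}.
$$
The same holds with $\Delta^{\frac\alpha2}$ in place of $\cL^\nu$. Since $\chi_z\geq0$ can be moved inside the infimum,
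$$
|I_z(\chi_zu)-\chi_zIu|\leq\hbar(\delta)\chi_z\|\bT g\|_\mX+E_z.
$$
Theorem \ref{ThConst}, applied to $I_z$ and $\chi_zu$, now gives
$$
\|\chi_zg\|_p\preceq\|\chi_zIu\|_p+\hbar(\delta)\big\|\chi_z\|\bT g\|_\mX\big\|_p+\|E_z\|_p.
$$
Take the $L^p$-norm in $z$, noting that $p\alpha/2>d$. By Corollary \ref{CoT} and \eqref{MP},
$$
\|g\|_p\leq C\|Iu\|_p+C\hbar(\delta)\|g\|_p+C_\delta\big(\|u\|_p+\|\Delta^{\frac\alpha4}u\|_p\big).
$$
Choose $\delta$ small, and use $\|\Delta^{\frac\alpha4}u\|_p\preceq\|u\|_p^{1/2}\|g\|_p^{1/2}$.
\end{proof}

\subsection{Proof of Theorem \ref{Main}}
Let $0\leq\chi\leq1$ be smooth and radial, equal to $1$ on $B_1$ and supported in $B_2$. For $n\geq1$ define
$$
\nu^n_\theta(\dif y):=\chi(ny)|y|^{-d-\alpha}\dif y+(1-\chi(ny))\nu_\theta(\dif y).
$$
There is $\Lambda'\geq\Lambda$, independent of $n$, such that these families satisfy {\bf (H)} with constant $\Lambda'$ and their sets $\cK_n$ contain $\cK$. Indeed, multiplication by $1-\chi(n\cdot)$ increases the Lipschitz constant of a test function in {\bf (H)} by at most a bounded factor. For a large fixed $K$, nondegeneracy at radii $r\leq K/n$ comes from the first term. At larger radii it comes from the second term and \eqref{Mom}. We let $p_0$ be the number $q$ in \eqref{q} computed with $\Lambda'$, and apply all earlier results with this constant.

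\medskip\noindent
(1) {\it Uniqueness and the a priori estimate.} Let $u_1,u_2\in H^{\alpha,p}$ solve \eqref{Eq} with data $f_1^a,f_2^a$. Both functions $w=\pm(u_1-u_2)$ satisfy $\lambda w-\sP_\cK w\leq\sup_a|f_1^a-f_2^a|$. By \eqref{Res},
\begin{align}\label{Lip}
\lambda\|u_1-u_2\|_p\leq C_4\big\|\sup\nolimits_a|f^a_1-f^a_2|\big\|_p.
\end{align}
This proves uniqueness. Comparison with the zero solution for zero data gives $\lambda\|u\|_p\leq C_4\|\bar f\|_p$. Since $|Iu|\leq\lambda|u|+\bar f$, Lemma \ref{LeFr} yields \eqref{Est}.

\medskip\noindent
(2) {\it The approximate equations.} Let $\sB_n$ be the operator in \eqref{Eq} built from $(\nu^n_\theta)$. Then $\sB_nu=c\Delta^{\frac\alpha2}u+G_nu$, where $c=c(d,\alpha)>0$ and
$$
|G_n0|\leq\bar f,\qquad|G_nu-G_nv|\leq C_n\cN(u-v).
$$
For $\lambda\geq1$ the resolvent $(\lambda-c\Delta^{\frac\alpha2})^{-1}$ maps $L^p$ into $H^{\alpha,p}$, and its norm from $L^p$ to $H^{\alpha/2,p}$ is $O(\lambda^{-1/2})$. By \eqref{MP} and the contraction principle in $H^{\alpha/2,p}$, the equation $\sB_nu=\lambda u$ is solvable in $H^{\alpha,p}$ for all data once $\lambda$ exceeds some $\lambda_n$.

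Suppose that it is solvable for all data at some $\lambda$, and let $\lambda'>0$ satisfy $0<\lambda-\lambda'\leq\lambda/(2C_4)$. Send $v\in L^p$ to the solution with parameter $\lambda$ and data $f^a+(\lambda-\lambda')v$. By \eqref{Lip} this map is a contraction of $L^p$, and its fixed point solves the equation with parameter $\lambda'$. Every $\lambda>0$ is reached in finitely many such steps.

\medskip\noindent
(3) {\it Passage to the limit.} Let $\sB_nu_n=\lambda u_n$. By step (1), $(u_n)$ is bounded in $H^{\alpha,p}$. Along a subsequence, $u_n$ converges to some $u\in H^{\alpha,p}$ weakly, and also boundedly and locally uniformly.

We have $\sup_\theta|\cL^{\nu^n_\theta}u-\cL^{\nu_\theta}u|\to0$ in $L^p$. This is clear for functions in $C_c^\infty$, and it extends to $H^{\alpha,p}$ by Corollary \ref{CoT}. Hence
$$
b_n:=\lambda u_n-\sB_nu\to b:=\lambda u-\sB u\ \mbox{ in }L^p_{loc}.
$$
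Since $b_n=\sB_nu_n-\sB_nu$, we also have $\sP_{\cK_n}(\pm(u_n-u))\geq\pm b_n$. Apply \eqref{Max}, rescaled to $B_{2r}(x_0)$, to $\pm(u_n-u)$ with $c=\pm b(x_0)$. Letting $n\to\infty$, we find
$$
|b(x_0)|\preceq[b-b(x_0)]_{q,B_{2r}(x_0)},\ \ r>0.
$$
By Lebesgue's differentiation theorem, $b=0$ a.e. Thus $u$ solves \eqref{Eq}. \qed

\medskip

With Example \ref{Ex}(a), Theorem \ref{Main} gives the statement on stable operators made in the introduction. With Example \ref{Ex}(b) and $\Sigma^a_x=\delta_{\sigma^a(x)}$, it gives the following result for \eqref{SDE}.

\begin{corollary}\label{CoSDE}
Let $L_t$ be a symmetric L\'evy process whose exponent is comparable to $|\xi|^\alpha$; for instance, $L_t$ may have independent symmetric $\alpha$-stable components. Suppose that the matrices $\sigma^a(x)$ and their inverses are uniformly bounded, and that $\sigma^a$ is uniformly continuous in $x$, uniformly in $a$. Then there is $p_0<\infty$ such that for $p\in(p_0,\infty)$, $\lambda>0$ and $\sup_a|f^a|\in L^p$, equation \eqref{Bell} has a unique solution $u\in H^{\alpha,p}$. This solution satisfies \eqref{Est}.
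\end{corollary}

\end{document}
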